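\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Motion of Quantized Vortex Lines\\ in Dilute Bose Gases in the TF Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
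We derive the law of motion of quantized vortex lines from the many-body Schr\"odinger equation of a dilute, trapped Bose gas in three dimensions. The limit is the Thomas--Fermi (TF) limit, with a coupling parameter that may grow like a small power of the particle number. Closed lines of any shape, possibly knotted or linked, follow the binormal curvature flow, corrected by the density gradient, as long as this flow stays smooth and embedded. The same proof establishes the vortex filament conjecture for the Gross--Pitaevskii equation with well-prepared data.
\end{abstract}

\section{Introduction}

A stirred or rotating Bose--Einstein condensate carries its vorticity on lines of quantized circulation. These lines bend, oscillate and close up into rings \cite{Afta,Fe}. Their motion is usually described by the local induction law: a line moves along its binormal with a speed proportional to its curvature, and in a trap it also drifts along the level surfaces of the density \cite{SF}. For a quantum gas this law rests on two approximations. First, the many-body Schr\"odinger equation is replaced by the Gross--Pitaevskii (GP) equation. Then the coupling parameter $g=4\pi Na$, with $N$ the particle number and $a$ the scattering length, is taken to be large. This is the Thomas--Fermi (TF) limit, in which the relative size $\eps$ of a vortex core tends to zero.

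For fixed $g$ the first approximation is a theorem, both for ground states \cite{LS} and for the time evolution \cite{ESY,Pickl,BOS}. Bru, Correggi, Pickl and Yngvason \cite{BCPY} pointed out that such theorems do not cover a coupling that grows with $N$. They obtained the leading TF energy and density of a rotating gas directly from the many-body Hamiltonian. Individual vortices do not affect that order, and the bending of the lines was left aside. The static theory has advanced considerably since then; see \cite{Junge,OAI} for condensation far beyond the GP regime. The dynamics presents a separate difficulty. The known comparisons with a GP solution lose a factor at least exponential in the time, measured in units of the inverse chemical potential. A vortex line needs about $\eps^{-2}/|\log\eps|$ such units to move a visible distance. Condensation in the TF regime has been propagated for softer interactions \cite{DG}, and Euler equations have been derived in \cite{GoP,CSWZ}, but these results do not resolve single vortices.

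The second approximation is known as the vortex filament conjecture for the GP equation. Jerrard \cite{J} proved it for circles, and obtained a conditional weak form for general curves. Further special cases are travelling rings \cite{BeOS}, leapfrogging rings \cite{JS18}, nearly parallel lines \cite{JS21}, and point vortices in an inhomogeneous planar condensate \cite{JS15b}. Jerrard and Smets \cite{JS15} proved that smooth binormal flows are stable within a class of weak ones. We know of no earlier proof of the conjecture for a general curve.

In the present paper both approximations are justified at once, for closed lines and for $1\ll g\le N^\kappa$ with some $\kappa>0$. The interaction has a range comparable to its scattering length, as in \cite{BCPY}. We never approximate the wave function by a solution of the GP equation. Instead we follow a single quantity, the energy in excess of what the expected vortex lines require, and show that it grows at most at a rate proportional to itself.

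Two ingredients make this possible. The first concerns GP theory. The stress near a vortex deviates from its ideal value by the \emph{square root} of the excess energy, which is too much for a Gronwall argument. We adjust the comparison field of \cite{JS15} so that its strain is isotropic in the plane normal to the line. The required inequality then becomes a lower bound for a vortex energy in an anisotropic metric. That bound, a version of the product estimate of \cite{SS}, follows from the Jacobian estimate of \cite{JSo}.

The second ingredient is a momentum balance for the many-body system. It agrees with an average of GP balances up to an error that is bounded by the energy missed by GP theory, with a constant independent of $\eps$. Its proof combines a completion of the square in the spirit of \cite{Brooks}, a two-body corrector as in \cite{Pickl}, a second moment bound as in \cite{ESY,NRS}, and coherent state measures \cite{AN}. The way the balance is used is modelled on weak--strong uniqueness for measure-valued fluid flows \cite{BDS}.

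Section 2 contains the setting and the results. Section 3 treats the passage from GP theory to the motion of curves. The quantum mechanical (QM) theorems are proved in Section 4, and initial states are constructed in the Appendix.

\section{General Setting and Main Results}

We consider $N$ bosons in $\R^3$, in units with $\hbar=2m=1$, with Hamiltonian
\begin{equation}\label{H}
H=\sum_{j=1}^N\big(-\Delta_j+\eps^{-2}V(x_j)\big)+\sum_{i<j}v_a(x_i-x_j),\qquad 4\pi Na=\eps^{-2}.
\end{equation}
Here $v_a=a^{-2}v(\cdot/a)$. The fixed potential $v\in C_c^\infty(\R^3)$ is radial and nonnegative, has $v(0)>0$ and scattering length $1$, and vanishes for $|x|\ge R_0$. The trap potential $V\in C^1(\R^3)$ is nonnegative and satisfies, for some $s\ge2$,
\begin{equation}\label{V}
c|x|^2-C\le V(x)\le C(1+|x|)^s,\qquad |\nabla V|\le C(1+V).
\end{equation}
No symmetry of $V$ is assumed. If $V$ is homogeneous of order $s$, then \eqref{H} is the Hamiltonian of \cite{BCPY} at rest, with lengths measured in units of the TF radius and $\eps^{-2}=g^{(s+2)/(s+3)}$. We write $\ell=|\log\eps|$.

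The \emph{GP functional} is
\[
\mathcal E^{\rm GP}[\psi]=\int|\nabla\psi|^2+\eps^{-2}\big(V|\psi|^2+|\psi|^4\big).
\]
Its minimum under $\|\psi\|_2=1$ is denoted by $E^{\rm GP}$. The positive minimizer $\eta$ solves
\begin{equation}\label{eta}
-\eps^2\Delta\eta+(V+2\eta^2)\eta=\mu_\eps\eta .
\end{equation}
The \emph{TF density} is $\rho=\frac12[\mu-V]_+$, with $\mu$ fixed by $\int\rho=1$. Let $\cD$ be the open set of points at which $\rho>0$ and near which $V$ is $C^\infty$.

A \emph{filament flow} is a smooth family $\gamma_\sigma$, $0\le\sigma\le\sigma_*$, of finite unions of disjoint, embedded, oriented closed curves $\gamma^i_\sigma\subset\cD$ that satisfies
\begin{equation}\label{law}
\partial_\sigma\gamma=\tau\times\big(\partial_l\tau-\nabla\log\rho\big).
\end{equation}
Here $l$ is arc length and $\tau=\partial_l\gamma$. The first term on the right is the curvature times the binormal, and the second is the drift found in \cite{SF}. The weighted length of each component is conserved, and we put $L=\oint_{\gamma_\sigma}\rho\dd l$.

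Where $V$ is constant, \eqref{law} is the binormal curvature flow, which can be solved for a positive time starting from any smooth embedded curve \cite{SSB}. In a smooth axially symmetric trap, coaxial circles give solutions for all times: they move along the level lines of $r\rho(r,z)$. In general we take the flow as given.

The current of a normalized bosonic wave function is
\[
j_\Psi(x_1)=\Im\int\overline\Psi\,\nabla_1\Psi\dd x_2\cdots\dd x_N .
\]
Its vorticity $\omega_\Psi=\curl(j_\Psi/\rho)$ is the distribution
\[
\omega_\Psi(Z)=\int\rho^{-1}j_\Psi\cdot\curl Z,\qquad Z\in C_c^\infty(\cD;\R^3).
\]
A line with one quantum of circulation corresponds to $\omega_\gamma(Z)=2\pi\oint_\gamma Z\cdot\tau\dd l$. Our main result is the following.

\begin{theorem}[QM vortex motion]\label{main}
There is a number $n$, depending only on $s$, with the following property. Let $\gamma_\sigma$ be a filament flow, and let $\eps\to0$ with $N\ge\eps^{-n}$. Suppose that the normalized bosonic states $\Psi_0$ satisfy
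\begin{equation}\label{prep}
\omega_{\Psi_0}\to\omega_{\gamma_0}\ \text{ as distributions on }\cD,\qquad
N^{-1}\la\Psi_0,H\Psi_0\ra\le E^{\rm GP}+\big(2\pi L+o(1)\big)\ell .
\end{equation}
Then $\Psi_t=e^{-itH}\Psi_0$ satisfies, for every $Z\in C_c^\infty(\cD;\R^3)$,
\[
\sup_{0\le\sigma\le\sigma_*}\big|\omega_{\Psi_{\sigma/\ell}}(Z)-\omega_{\gamma_\sigma}(Z)\big|\to0 .
\]
\end{theorem}

For a homogeneous trap the condition on $N$ reads $g\le N^\kappa$. Neither condensation nor a particular correlation structure is assumed in \eqref{prep}.

\begin{proposition}[Initial states]\label{init}
For every $\gamma_0$ there are states that satisfy \eqref{prep}.
\end{proposition}

For a one-particle function we write $j(u)=\Im(\bar u\nabla u)$ and $\omega(u)=\curl j(u)$. The next theorem is the vortex filament conjecture in its usual, homogeneous form.

\begin{theorem}[GP vortex motion]\label{gp}
Let $\gamma_\sigma$ be a filament flow with $\rho\equiv1$ and $\cD=\R^3$. Let $u_t$ be the finite energy solution \cite{Ger} of
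\[
i\partial_tu=-\Delta u+2\eps^{-2}(|u|^2-1)u .
\]
Suppose that, as $\eps\to0$, $\omega(u_0)\to\omega_{\gamma_0}$ as distributions and
\[
\int|\nabla u_0|^2+\eps^{-2}(|u_0|^2-1)^2\le\big(2\pi L+o(1)\big)\ell .
\]
Then $\omega(u_{\sigma/\ell})\to\omega_{\gamma_\sigma}$ as distributions, uniformly for $0\le\sigma\le\sigma_*$.
\end{theorem}

To state the link between the two levels, define the excess energy
\[
\cG(\psi)=\mathcal E^{\rm GP}[\psi]-E^{\rm GP}-\eps^{-2}\mu_\eps(\|\psi\|_2^2-1).
\]
For a vector field $Y$, let $S$ be the symmetric part of $\nabla Y$, and put
\begin{equation}\label{stress}
\cS_Y(\psi)=\int2\nabla\bar\psi\cdot S\nabla\psi-\big(\tfrac12\Delta\dv Y+\eps^{-2}Y\cdot\nabla V\big)|\psi|^2+\eps^{-2}(\dv Y)|\psi|^4 .
\end{equation}
Along the GP evolution, $\cS_Y$ is the time derivative of $\int Y\cdot j(\psi)$. We call a smooth family $Y_t$ \emph{admissible} if it is supported in $|x|\le\eps^{-1}$ and $\|Y_t\|_{C^3}+\|\partial_tY_t\|_{C^1}\le\eps^{-10}$.

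\begin{theorem}[QM momentum balance]\label{bal}
There are $n=n(s)$ and $C=C(v)$ such that the following holds for small $\eps$ and $N\ge\eps^{-n}$. Let $\Psi_0$ be a normalized bosonic state in the spectral subspace $H\le N\eps^{-10}$. Put $j_t=j_{\Psi_t}$ and $e=N^{-1}\la\Psi_0,H\Psi_0\ra-E^{\rm GP}$. Then there are probability measures $\nu_t$ on $C_c^\infty(\R^3)$ such that, for all $t$ and every admissible $Y$,
\begin{gather}
\cR_t\equiv e-\int\cG\dd\nu_t\ge-\eps,\label{b1}\\
\Big|\int Y_t\cdot j_t-\int\Big[\int Y_t\cdot j(\psi)\Big]\dd\nu_t\Big|\le\eps,\label{b2}\\
\Big|\frac{\rm d}{{\rm d}t}\Big(\int Y_t\cdot j_t-c_Y(t)\Big)-\int\Big[\int\partial_tY_t\cdot j(\psi)+\cS_{Y_t}(\psi)\Big]\dd\nu_t\Big|\le C\|\nabla Y_t\|_\infty|\cR_t|+\eps .\label{b3}
\end{gather}
Here $c_Y$ is a $C^1$ function with $|c_Y|\le\eps$.
\end{theorem}

Theorem \ref{bal} holds for all times and makes no reference to vortices. In Section 3 we show that \eqref{b1}--\eqref{b3} imply the law of motion, which proves Theorem \ref{gp}. In Section 4 we prove Theorem \ref{bal} and deduce Theorem \ref{main}.

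\section{From GP to the Motion of Curves}

This section covers both the trapped case and the homogeneous one. In the latter, $\eta=\rho=1$, $\nabla V=0$, and $\cG$ is the energy that appears in Theorem \ref{gp}.

\subsection{Factoring out the Ground State}

\begin{lemma}[The GP density inside the cloud]\label{dens}
If $O\Subset\cD$, then $\|\eta^2-\rho\|_{C^1(O)}\le C\sqrt\eps$ and $\|\eta\|_{C^k(O)}\le C_k\eps^{-k}$.
\end{lemma}

\begin{proof}
Let $E^{\rm TF}=\int V\rho+\rho^2$. The trial function $\rho/\sqrt{\rho+\eps}$, normalized, gives $\eps^2E^{\rm GP}\le E^{\rm TF}+C\eps$. On the other hand, $\eps^2E^{\rm GP}\ge E^{\rm TF}+\|\eta^2-\rho\|_2^2$. Since $\mu_\eps=\eps^2E^{\rm GP}+\int\eta^4$ and $\mu=E^{\rm TF}+\int\rho^2$, it follows that $|\mu_\eps-\mu|\le C\sqrt\eps$.

Put $\rho_\eps=(\mu_\eps-V)/2$. The maximum principle gives $\eta^2\le\mu_\eps/2$. On a ball compactly contained in $\cD$, all sufficiently small multiples of the first Dirichlet eigenfunction are strict subsolutions of \eqref{eta}, uniformly for small $\eps$. Increasing the multiple from zero shows that $\eta\ge c$ on a smaller ball. There $\delta=\eta-\sqrt{\rho_\eps}$ solves
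\[
-\eps^2\Delta\delta+2\eta(\eta+\sqrt{\rho_\eps})\delta=\eps^2\Delta\sqrt{\rho_\eps}.
\]
Comparison with $C\eps^2+C\exp\{c(|x-x_0|^2-R^2)/\eps\}$, where $x_0$ and $R$ are the center and radius of the ball, gives $|\delta|\le C\eps^2$ in the interior. Hence $|\Delta\delta|\le C$ and $|\nabla\delta|\le C\eps$. The higher derivatives are bounded by elliptic regularity on the scale $\eps$.
\end{proof}

Write $\psi=\eta u$. Integration by parts with \eqref{eta} gives the identity of \cite{LM},
\begin{equation}\label{LM}
\cG(\psi)=\int\eta^2|\nabla u|^2+\eps^{-2}\eta^4(|u|^2-1)^2 .
\end{equation}
For $X\in C_c^\infty(\cD;\R^3)$ take $Y=\eta^{-2}\curl X$. Then
\begin{gather}
\int Y\cdot j(\psi)=\int X\cdot\omega(u),\label{cur}\\
\cS_Y(\psi)=\int2\eta^2\,\nabla\bar u\cdot S\nabla u-\eps^{-2}\eta^2(Y\cdot\nabla\eta^2)(|u|^2-1)^2 .\label{Su}
\end{gather}
To see \eqref{Su}, note that \eqref{stress} is the derivative of $\cG$ in the direction $Y\cdot\nabla\psi+\frac12(\dv Y)\psi$. Since $\dv(\eta^2Y)=0$, this direction equals $\eta\,Y\cdot\nabla u$. Now differentiate \eqref{LM} and integrate by parts.

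\subsection{The Comparison Field}

For a symmetric matrix $A$ and a unit vector $\xi$, let $A_\xi$ be the restriction of the quadratic form $A$ to the plane $\xi^\perp$. Let $d$ be the distance to $\gamma_\sigma$.

\begin{lemma}[Comparison field]\label{cal}
Given a filament flow, there are vector fields $X^i$ and functions $\beta^i$, smooth in $(x,\sigma)$ and supported in a fixed compact subset of $\cD$, with the following properties. At each $\sigma$ the $X^i$ have disjoint supports. Put $X=\sum_iX^i$, and let $S^i$ be the symmetric part of $\nabla(\rho^{-1}\curl X^i)$. Then
\begin{equation}\label{c1}
X^i=\rho\tau\ \text{ on }\gamma^i_\sigma,\qquad |X|\le\rho\,\big(1-\min(d^2,1)\big).
\end{equation}
Moreover, for all large $K$, all $x\in\cD$, all unit vectors $\xi$ and both signs,
\begin{equation}\label{c2}
\big(KX\mp(\partial_\sigma X^i-\nabla\beta^i)\big)\cdot\xi\le\rho\sqrt{\det(K\pm2S^i)_\xi}\,.
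\end{equation}
\end{lemma}

\begin{proof}
We construct the fields in disjoint thin tubes around the components. Fix one component and drop its index. All choices below are smooth in $\sigma$, and all constants are uniform in $\sigma$.

\emph{Step 1: isotropy.} In the tube write $x=\gamma(l)+y$ with $y\perp\tau(l)$, and extend $\tau$ by $\tau(x)=\tau(l)$. Let $Q(l)$ be a traceless symmetric map of the normal plane, and let $\Lambda$ be a constant with $\Lambda+Q\ge1$. Put
\[
q=y\cdot(\Lambda+Q)y,\qquad X=\rho\,\vartheta(q)\,\tau .
\]
Here $\vartheta$ is smooth, $\vartheta(q)=1-q$ near $0$, $0\le\vartheta(q)\le[1-q]_+$, and the support of $\vartheta$ is so small that $X$ is supported inside the tube. Then \eqref{c1} holds, and in the tube
\begin{equation}\label{coer}
\mathsf c(x,\xi)\equiv\rho-X\cdot\xi=\rho(1-\vartheta)+\tfrac12\rho\vartheta|\xi-\tau|^2\ge c\big(|y|^2+|\xi-\tau|^2\big).
\end{equation}
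Let $\mathbb J$ be the rotation $\tau\times{}$ of the normal plane. We have
\[
Y\equiv\rho^{-1}\curl X=\rho^{-1}\curl(\rho\tau)+2\mathbb J(\Lambda+Q)y+O(|y|^2).
\]
The matrix $\mathbb J\Lambda$ is antisymmetric, and $Q\mapsto\mathbb JQ$ is a bijection of the traceless symmetric maps. We can therefore choose $Q$, independently of $\Lambda$, so that $S_\tau$ is a multiple of the identity on $\gamma$. The two eigenvalues $s_1,s_2$ of $S_\xi$ then satisfy
\begin{equation}\label{iso}
(s_1-s_2)^2\le C\,\mathsf c(x,\xi).
\end{equation}

\emph{Step 2: the law of motion.} Define
\[
B(x,\xi)=\partial_\sigma X\cdot\xi+\rho\tr S_\xi=\partial_\sigma X\cdot\xi+\rho\,(\dv Y-\xi\cdot S\xi).
\]
For a closed curve $\Gamma$ in the tube, with unit tangent $\xi$, put
\[
I_\sigma(\Gamma)=\oint_\Gamma\mathsf c\dd l,\qquad
\mathsf k=\rho^{-1}\big(\partial_l(\rho\xi)-\nabla\rho\big),\qquad \mathsf v_\Gamma=\xi\times\mathsf k .
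\]
Then $\mathsf k\perp\xi$, and \eqref{law} says that $\partial_\sigma\gamma=\mathsf v_\gamma$. The first variation of $I_\sigma$ in a direction $z$ is
\[
I_\sigma'(\Gamma)[z]=-\oint_\Gamma\rho\,\big(\mathsf k\cdot z+Y\cdot(z\times\xi)\big)\dd l .
\]
For $z=\mathsf v_\Gamma$ it equals $-\oint\rho Y\cdot\mathsf k=\oint\rho(\xi\cdot S\xi-\dv Y)$, where we used $\dv(\rho Y)=0$. Hence
\begin{equation}\label{BI}
\oint_\Gamma B\dd l=-(\partial_\sigma I_\sigma)(\Gamma)-I'_\sigma(\Gamma)[\mathsf v_\Gamma].
\end{equation}

Take $\Gamma=\gamma_\sigma+\lambda z$, with $z$ a smooth field on the parameter circle. The function $(\sigma,\lambda)\mapsto I_\sigma(\gamma_\sigma+\lambda z)$ is smooth and nonnegative, and it vanishes at $\lambda=0$. Its $\sigma$-derivative is therefore $O(\lambda^2)$, that is,
\[
(\partial_\sigma I_\sigma)(\Gamma)+I'_\sigma(\Gamma)[\mathsf v_\gamma]=O(\lambda^2).
\]
Both the density of $I'_\sigma(\Gamma)$ and $\mathsf v_\Gamma-\mathsf v_\gamma$ are $O(\lambda)$. So \eqref{BI} gives $\oint_\Gamma B\dd l=O(\lambda^2)$. In other words, $\gamma$ is a critical point of $\oint B\dd l$, with critical value zero.

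\emph{Step 3: subtracting a gradient.} Extend $B$ to be positively homogeneous of degree one in $\xi$, and let $p(l)=\partial_\xi B(\gamma,\tau)$. Then $\oint p\cdot\tau=\oint B=0$. The function
\[
\int_0^lp\cdot\tau\dd l'+p(l)\cdot y
\]
is thus well defined in the tube. Cutting it off away from $\gamma$ gives a function $\beta$ with $\nabla\beta=p$ on $\gamma$.

Put $\tilde B=B-\nabla\beta\cdot\xi$. It has the same integral over closed curves as $B$, so $\gamma$ satisfies its Euler--Lagrange equation $\partial_x\tilde B=\partial_l\partial_\xi\tilde B$. Since $\partial_\xi\tilde B=0$ at $(\gamma,\tau)$, also $\tilde B=0$ and $\partial_x\tilde B=0$ there. By Taylor's formula and \eqref{coer}, $|\tilde B|\le C\mathsf c$.

Finally, \eqref{iso} gives, for large $K$,
\[
\sqrt{\det(K\pm2S)_\xi}=\sqrt{(K\pm\tr S_\xi)^2-(s_1-s_2)^2}\ge K\pm\tr S_\xi-C\mathsf c .
\]
The right side of \eqref{c2} thus exceeds the left side by at least $K\mathsf c\pm\tilde B-C\mathsf c\ge0$. Outside the $i$th tube, \eqref{c2} reduces to $|X|\le\rho$.
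\end{proof}

\subsection{Lower Bound for the Vortex Energy}

Write $E_O(u)=\int_O|\nabla u|^2+\eps^{-2}(|u|^2-1)^2$. We use the following consequence of \cite[Theorem 2.1]{JSo}. Let $O\subset\R^2$ be bounded and open, and let $1<\lambda\le2$. There are $\alpha,C>0$ such that, for Lipschitz $\phi$ with compact support in $O$ and for $E_O(u)\le\ell^3$,
\begin{equation}\label{JS}
\Big|\int\phi\curl j(u)\Big|\le\frac\lambda\ell\|\phi\|_\infty\int_{\supp\phi}\Big(|\nabla u|^2+\frac{(|u|^2-1)^2}{2\eps^2}\Big)+C\eps^\alpha\|\phi\|_{C^{0,1}} .
\end{equation}

\begin{lemma}[Anisotropic lower bound]\label{aniso}
Let $O'\Subset O\subset\R^3$ be bounded open sets, and let $c>0$. Let $Z$ be a vector field supported in $O'$, and let $A\ge c$ be a symmetric matrix field on $O$. Assume that $Z\cdot\xi\le\sqrt{\det A_\xi}$ for all unit vectors $\xi$. Then
\[
\ell\int Z\cdot\omega(u)\le\int_O\Big(\nabla\bar u\cdot A\nabla u+c\,\eps^{-2}(|u|^2-1)^2\Big)+o(1)\big(\ell+E_O(u)\big).
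\]
The term $o(1)$ is uniform in $u\in H^1(O)$, and in $Z$ and $A$ with bounded $C^{0,1}$ norms.
\end{lemma}

\begin{proof}
In the plane, if $E_O(u)>\ell^3$, the left side of \eqref{JS} is at most
\[
\|\nabla\phi\|_\infty\|u\|_2\|\nabla u\|_2\le C\|\nabla\phi\|_\infty\ell^{-3/2}E_O(u).
\]
So \eqref{JS} holds for all $u$, with an error $o(1)(1+E_O(u)/\ell)$. Replacing $\eps$ by a fixed multiple of itself, we may give the potential term any fixed positive coefficient. Next apply the estimate to the layers
\[
\operatorname{sgn}\phi\cdot\min\big([|\phi|-k\delta]_+,\delta\big),\qquad k=0,1,\dots,
\]
and sum over $k$. This replaces $\|\phi\|_\infty$ by the weight $|\phi|+\delta$ inside the integral. Integrate over parallel planes in $\R^3$, and let $\lambda\to1$ and $\delta\to0$ after $\eps\to0$. For every constant unit vector $\mathbf e$ we obtain
\begin{equation}\label{wJS}
\ell\Big|\int\phi\,\mathbf e\cdot\omega(u)\Big|\le\int|\phi|\Big(|\nabla u|^2+c\,\eps^{-2}(|u|^2-1)^2\Big)+o(1)\big(\ell+E_O(u)\big).
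\end{equation}

Now take a partition of unity $\theta_k$ on $O'$, subordinate to balls of radius $\delta$ with centers $x_k$. In the $k$th ball use the coordinates $x'=A(x_k)^{-1/2}x$. Then
\[
\nabla\bar u\cdot A(x_k)\nabla u=|\nabla'u|^2,\qquad Z\cdot\omega=Z'\cdot\omega',\qquad Z'=(\operatorname{cof}A(x_k))^{-1/2}Z .
\]
Since $\det A_\xi=\xi\cdot(\operatorname{cof}A)\xi$, the hypothesis says that $|Z'(x_k)|\le1$. Apply \eqref{wJS} to $\theta_kZ'(x_k)$ and to the three components of $\theta_k(Z'-Z'(x_k))$. The constant Jacobian of the change of variables appears on both sides. Summing over $k$ proves the claim with an additional error $C\delta E_O(u)$, and $\delta$ is arbitrary.
\end{proof}

Define the modulated energy
\[
\cF_\sigma(\psi)=\ell^{-1}\cG(\psi)-\int X_\sigma\cdot\omega(u).
\]

\begin{proposition}[The stress is bounded by the modulated energy]\label{static}
Let $Y^i=\eta^{-2}\curl X^i$. For every sufficiently large fixed $K$, uniformly in $\sigma$ and $\psi$,
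\[
\Big|\int\partial_\sigma X^i\cdot\omega(u)+\ell^{-1}\cS_{Y^i}(\psi)\Big|\le K\cF_\sigma(\psi)+o(1)\big(1+\ell^{-1}\cG(\psi)\big).
\]
\end{proposition}

\begin{proof}
Let $O\Subset\cD$ be an open set containing the supports of all $X^i$ and $\beta^i$. By \eqref{LM}, \eqref{Su} and Lemma \ref{dens}, we have $E_O(u)\le C\cG(\psi)$ and, for large $K$,
\[
K\cG\pm\cS_{Y^i}\ge\int_O\Big(\rho\,\nabla\bar u\cdot(K\pm2S^i)\nabla u+\eps^{-2}(|u|^2-1)^2\Big)-o(1)\cG .
\]
By \eqref{c2}, Lemma \ref{aniso} applies with $A=\rho(K\pm2S^i)$ and $Z=KX\mp(\partial_\sigma X^i-\nabla\beta^i)$. Since $\int\nabla\beta^i\cdot\omega(u)=0$, the two signs give the assertion.
\end{proof}

\subsection{Stability of the Filament Flow}

\begin{proposition}[Balance implies motion]\label{stab}
Suppose that vector fields $j_t$, probability measures $\nu_t$ and a number $e$ satisfy \eqref{b1}--\eqref{b3} for $0\le t\le\sigma_*/\ell$. Suppose also that $e\le(2\pi L+o(1))\ell$ and $\curl(j_0/\rho)\to\omega_{\gamma_0}$. Then $\curl(j_{\sigma/\ell}/\rho)\to\omega_{\gamma_\sigma}$ as distributions on $\cD$, uniformly in $\sigma$.
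\end{proposition}

\begin{proof}
Throughout, $t=\sigma/\ell$. By \eqref{b1}, $\int\cG\dd\nu_t\le C\ell$. Put
\[
\Omega_\sigma(Z)=\int\eta^{-2}j_t\cdot\curl Z .
\]
By \eqref{b2} and \eqref{cur}, $\Omega_\sigma(Z)$ is the $\nu_t$-average of $\int Z\cdot\omega(u)$, up to $O(\eps)$. For $O\Subset\cD$ we have $\int_O|j(\psi)|\le C(1+\cG)$. So, by \eqref{b2} and Lemma \ref{dens}, replacing $\eta^2$ by $\rho$ in $\Omega_\sigma(Z)$ changes it by $O(\sqrt\eps\,\ell)$. It therefore suffices to study $\Omega_\sigma$.

The fields $Y^i_{\ell t}$ are admissible, and $\|\nabla Y^i\|_\infty\le C$. Put
\[
m_i(\sigma)=\Omega_\sigma(X^i_\sigma)-c_{Y^i}(t),\qquad F(\sigma)=\frac e\ell-\sum_im_i(\sigma).
\]
Then
\[
F=\int\cF_\sigma\dd\nu_t+\cR_t/\ell+o(1).
\]
Proposition \ref{static} shows in particular that $\int\cF_\sigma\dd\nu_t\ge-o(1)$, so $F\ge-o(1)$. The same proposition, with \eqref{b1} and \eqref{b3}, gives for large $K$
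\[
|m_i'|\le K\int\cF_\sigma\dd\nu_t+C|\cR_t|/\ell+o(1)\le KF+o(1).
\]
By hypothesis $F(0)\le o(1)$. Gronwall's inequality yields $F\to0$ uniformly, and hence
\begin{equation}\label{mi}
\Omega_\sigma(X^i_\sigma)=m_i(0)+o(1)=2\pi\oint_{\gamma^i_\sigma}\rho\dd l+o(1).
\end{equation}

Given a test field $Z$, let $\alpha_i=\oint_{\gamma^i}Z\cdot\tau\big/\oint_{\gamma^i}\rho$. The field $Z-\sum\alpha_iX^i$ has zero circulation along each component. As in Step 3 of Lemma \ref{cal},
\[
Z=\sum_i\alpha_iX^i+\nabla\beta+Z_1,\qquad Z_1=0\ \text{ on }\gamma_\sigma,
\]
with smooth compactly supported $\beta$ and $Z_1$, uniformly in $\sigma$. By \eqref{c1}, $|X+\lambda Z_1|\le(1+C\lambda^2)\rho$ for real $\lambda$. Lemma \ref{aniso} with $A=(1+C\lambda^2)\rho$ gives
\[
\Omega_\sigma(X+\lambda Z_1)\le(1+C\lambda^2)\,e/\ell+o(1).
\]
But $\Omega_\sigma(X)=e/\ell+o(1)$, so $\lambda\Omega_\sigma(Z_1)\le C\lambda^2+o(1)$. Taking $\lambda$ small and of either sign shows that $\Omega_\sigma(Z_1)\to0$. Since $\Omega_\sigma(\nabla\beta)=0$, \eqref{mi} completes the proof.
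\end{proof}

\begin{proof}[Proof of Theorem \ref{gp}]
The solution is continuous in $H^1_{\rm loc}$ and conserves energy \cite{Ger}. Since $|u|^2u\in L^2_{\rm loc}$, mollification justifies the identity $\frac{\rm d}{{\rm d}t}\int Y\cdot j(u)=\cS_Y(u)$. Apply Proposition \ref{stab} with $j_t=j(u_t)$, $\nu_t=\delta_{u_t}$, $e=\cG(u_0)$ and $c_Y=0$.
\end{proof}

\section{Proofs of the QM Limit Theorems}

Until Section 4.4, $\Psi=\Psi_t$ is as in Theorem \ref{bal}. All estimates are uniform in $t$. We use three auxiliary lengths,
\[
r=\eps^{n_1},\qquad b=\eps^{n_2},\qquad r'=\eps^{n_3},\qquad 1\ll n_1\ll n_2\ll n_3\ll n .
\]
The symbols $P$ and $P_r$ stand for quantities bounded by $\eps^{-C}$ and $r^{-C}$, respectively, where $C$ depends only on $s$. For instance, $Na\le P$. We call a term \emph{negligible} if it is bounded by
\[
Pr^{1/8}+P_r\big(b^{1/2}+r'b^{-3}\big)+(r')^{-C}N^{-1}.
\]
The signs $\simeq$ and $\lesssim$ denote equality and inequality up to negligible terms. Choosing $n_1,n_2,n_3,n$ in this order makes the sum of all negligible terms smaller than $\eps$.

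We write $x=x_1-x_2$ and $v_{ij}=v_a(x_i-x_j)$. The energy bound and the symmetry of $\Psi$ give
\begin{equation}\label{apriori}
\|\nabla_1\Psi\|+\|(1+V(x_1))^{1/2}\Psi\|+N^{1/2}\|v_{12}^{1/2}\Psi\|\le P .
\end{equation}

\subsection{Smoothing and the Measures $\nu_t$}

Fix an even function $\varphi\in C_c^\infty(|y|<1)$ with $\varphi\ge0$, $\hat\varphi\ge0$ and $\int\varphi=1$, and put $\varphi_r=r^{-3}\varphi(\cdot/r)$. Let $\zeta\in C_c^\infty(|y|<2)$ satisfy $0\le\zeta\le1$, with $\zeta=1$ on the unit ball. Define the one-particle operator
\[
Tu=\zeta(r\,\cdot)\big[\varphi_r*(\zeta(r\,\cdot)u)\big].
\]
Then $0\le T\le1$, $\|[\nabla,T]\|\le Cr$ and $\|(1-T_1)\Psi\|\le Pr$. For any matrix field $A\ge0$, Jensen's inequality gives
\begin{equation}\label{jensen}
T A T\le\varphi_r*A .
\end{equation}

Call an operator a \emph{smoother} if its kernel is bounded by $P_r$ and supported in the ball of radius $2/r$ in each variable. Examples are $T$, $\nabla T$ and $[-\Delta+\eps^{-2}V,T]$. For smoothers $T'$ and $T''$ we have, pointwise,
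\begin{equation}\label{point}
|T'_1T''_2\Psi|\le P_r\,G(x_3,\dots,x_N),\qquad G^2=\int|\Psi|^2\dd x_1\dd x_2,\qquad\|G\|=1,
\end{equation}
and the left side vanishes unless $|x_1|,|x_2|\le2/r$. We put
\[
\Phi_j=T_1T_j\Psi,\qquad\Phi=\Phi_2,\qquad\varrho(y)=\int|\Phi(y,y,x_3,\dots)|^2\dd x_3\cdots\dd x_N .
\]

\begin{lemma}[Classical ensemble]\label{nu}
There is a probability measure $\nu=\nu_t$ on $C_c^\infty(\R^3)$ with the following two properties. Let $\mathsf q$ be a quadratic form in $\psi$ and $\nabla\psi$, and let $M$ be a function. If $M$ and the coefficients of $\mathsf q$ are bounded by $P_r$ on $|y|\le2/r$, then
\[
\int\mathsf q(\psi)\dd\nu\simeq\mathsf q(T_1\Psi),\qquad\int\Big[\int M|\psi|^4\Big]\dd\nu\simeq\int M\varrho .
\]
In $\mathsf q(T_1\Psi)$ the form acts on the first variable.
\end{lemma}

\begin{proof}
Cover the ball of radius $2/r$ by disjoint cubes of side $r'$. Let $e_1,\dots,e_k$ be their normalized characteristic functions, so that $k\le C(rr')^{-3}$, and let $\Pi$ be the projection onto their span. Let $b_i$ be the corresponding annihilation operators. The coherent state resolution of the identity for these $k$ modes defines a probability measure on $\mathbb C^k$ whose moments are
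\[
\int z^\alpha\bar z^{\alpha'}=\la\Psi,b^\alpha(b^*)^{\alpha'}\Psi\ra .
\]
Put $u=N^{-1/2}\sum z_ie_i$. Normal ordering shows that, for $p=1,2$, the average of $|u^{\otimes p}\ra\la u^{\otimes p}|$ differs from $\Pi^{\otimes p}\gamma^{(p)}\Pi^{\otimes p}$ by at most $Ck^4/N$ in trace norm. Here $\gamma^{(p)}$ is the reduced density matrix of $\Psi$, with trace one.

Let $\nu$ be the law of $\psi=Tu$. The kernel of $T$ is smooth, so $T(1-\Pi)$ and $\nabla T(1-\Pi)$ have norm at most $P_rr'$ from $L^2$ to $L^\infty$. This removes $\Pi$.
\end{proof}

\begin{lemma}[Contact terms]\label{contact}
Let $M(x_1,x)$ be a function supported in $|x|\le b$.

{\rm(i)} If $\sup_{x_1}\int|M|\dd x\le Pa$, then $N\la\Phi,M\Phi\ra\simeq N\int\varrho(x_1)\int M\dd x\dd x_1$.

{\rm(ii)} If $|M|\le Pab^{-3}$, then $N\la\Psi,M\Phi\ra\simeq N\la\Phi,M\Phi\ra$.
\end{lemma}

\begin{proof}
By \eqref{point}, replacing $x_2$ by $x_1$ in $\Phi$ costs $P_rb$. This proves (i).

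For (ii) we need a second moment bound. Let $J$ be convolution with $\varphi_{r'}$, and put
\[
k=(1-\Delta)J^2,\qquad\mathcal K=N^{-1}\sum_jk_j,\qquad m=\la\Psi,k_1(1-\Delta_2)\Psi\ra .
\]
The operator $k$ is a convolution with a kernel of range $2r'$ that is bounded by $(r')^{-C}$. Consider $\la\mathcal K\Psi,H\Psi\ra=\la k_1\Psi,H\Psi\ra$. All terms of $H$ except $\eps^{-2}V(x_1)$ and the $v_{1j}$ commute with $k_1$, and so contribute nonnegatively. By \eqref{V} and \eqref{apriori}, the term with $V(x_1)$ is at most $(r')^{-C}$ in absolute value. The terms with $v_{1j}$ are at most
\[
N\|v_{12}^{1/2}k_1\Psi\|\,\|v_{12}^{1/2}\Psi\|\le Na^{1/2}(r')^{-C}N^{-1/2}\le(r')^{-C'}.
\]
Since $\|H\Psi\|\le NP$ and $\la\Psi,k_1\Psi\ra\le P$, we get $m\le P(\|\mathcal K\Psi\|+1)$. Also $\|\mathcal K\Psi\|^2\le m+1$. Hence $m\le P$.

Let $\|\cdot\|_\theta$ be the norm $\|(1-\Delta_1)^{\theta/2}(1-\Delta_2)^{\theta/2}\,\cdot\,\|$, and put $\Psi'=J_1J_2\Psi$. We have shown that $\|\Psi'\|_1\le P$. Moreover $\|\Psi-\Psi'\|\le Pr'$, so $\|\Phi\|_1\le P$ as well. Since $\|\Psi'-\Phi\|\le Pr$, interpolation gives $\|\Psi'-\Phi\|_{7/8}\le Pr^{1/8}$.

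The norm $\|\cdot\|_{7/8}$ controls the $L^2$ norm of the restriction to each plane $x_1-x_2={\rm const}$. This follows from the Cauchy--Schwarz inequality in Fourier space, because $\int(1+p^2)^{-7/4}\dd p<\infty$. Therefore
\[
N|\la\Psi-\Phi,M\Phi\ra|\le Pb^{-3}\|\Psi-\Psi'\|+P\|\Psi'-\Phi\|_{7/8}\|\Phi\|_{7/8}\simeq0 .\qedhere
\]
\end{proof}

\subsection{Bounds on the QM Energy}

Put $h=-2\Delta_x+v_a$. Let $f_0$ be the zero energy scattering solution, so that $hf_0=0$ and $f_0=1-a/|x|$ for $|x|\ge R_0a$; see \cite{LSSY}. Let $f=1-\theta(x/b)(1-f_0)$, where $\theta$ is a smooth radial cutoff that equals $1$ on $|x|\le\frac12$ and $0$ on $|x|\ge1$. Then $0\le f\le1$ and
\begin{equation}\label{f}
|\nabla^k(1-f)|\le\frac{C_k\,w}{(a+|x|)^k},\qquad w\equiv\frac a{a+|x|}\,1_{|x|\le b}.
\end{equation}
In particular,
\[
\|w\|_2\le Cab^{1/2},\qquad\|\nabla f\|_1\le C\|w/|x|\|_1\le Cab,\qquad\|\nabla f\|_2^2\le Ca .
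\]
The function $W=hf$ is supported in $b/2\le|x|\le b$ and satisfies
\begin{equation}\label{W}
|W|+b|\nabla W|\le Cab^{-3},\qquad\int W=8\pi a .
\end{equation}
Hardy's inequality and \eqref{point} give a rule that we use repeatedly. If $T',T''$ are smoothers and $|M|\le P_rw/|x|$, then
\begin{equation}\label{hardy}
N|\la\Psi,MT'_1T''_2\Psi\ra|\le P_rN\|\nabla_1\Psi\|\,\|w\|_2\le P_rb^{1/2}\simeq0 .
\end{equation}

We now subtract the expected pair correlations. Define
\[
R=\sum_{j\ge2}\nabla f(x_1-x_j)\,\Phi_j,\qquad\Xi=\nabla_1\Psi-R,\qquad\Theta=\Psi-f(x)\Phi,
\]
and put $\bar v=a^{-2}1_{|x|\le R_0a}$.

\begin{lemma}[Completing the square]\label{square}
Let $A(x_1)$ be a real symmetric matrix field with $\|A\|_{C^1}\le P$. Let $U$ and $U_0$ be real functions of $(x_1,x)$ with $|U_0|\le P\bar v$ and $|U-U_0|\le Pw/|x|$. Put $\Sigma=-2A:\nabla^2f+U_0f$. Then
\begin{multline*}
\la\nabla_1\Psi,A\nabla_1\Psi\ra+\tfrac{N-1}2\la\Psi,U\Psi\ra\simeq\la\Xi,A\Xi\ra+\tfrac{N-1}2\la\Theta,U\Theta\ra\\
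+(N-1)\Re\la\Psi,\Sigma\Phi\ra-\tfrac{N-1}2\int\varrho(x_1)\int f\Sigma\dd x\dd x_1 .
\end{multline*}
\end{lemma}

\begin{proof}
By symmetry, the left side equals the first two terms on the right plus
\[
(N-1)\Re\big(2\la\nabla_1\Psi,A\nabla f\,\Phi\ra+\la\Psi,Uf\Phi\ra\big)-\la R,AR\ra-\tfrac{N-1}2\la\Phi,Uf^2\Phi\ra .
\]
Integrate by parts in the first term. The terms in which the derivative falls on $A$ or on $\Phi$ are negligible by \eqref{hardy}, and so is the contribution of $U-U_0$. This gives the term with $\la\Psi,\Sigma\Phi\ra$.

In $\la R,AR\ra$, the terms with two different indices sum to at most $P_rN^2\|\nabla f\|_1^2\le P_rb^2$, by \eqref{point}. The remaining terms of the last two expressions are
\[
-\tfrac{N-1}2\la\Phi,(2\nabla f\cdot A\nabla f+Uf^2)\Phi\ra .
\]
Replacing $U$ by $U_0$ costs $P_rb$. Now apply Lemma \ref{contact}(i) and integrate by parts in $x$.
\end{proof}

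\begin{proposition}[The energy defect]\label{defect}
We have $\|\Xi\|\le P$, $\|T_1\Xi-\nabla_1T_1\Psi\|\le Pr+P_rb$, and
\begin{equation}\label{Rlow}
\cR'\equiv\|\Xi\|^2-\|T_1\Xi\|^2+\tfrac{N-1}2\la\Theta,v_{12}\Theta\ra\lesssim\cR_t .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{square} with $A=1$ and $U=U_0=v_a$, so that $\Sigma=W$. We have $\int fW=8\pi a+O(a^2/b)$. By Lemma \ref{contact} and \eqref{W}, the last two terms of Lemma \ref{square} add up to $(8\pi-4\pi)aN\int\varrho$, up to negligible errors. Hence
\[
N^{-1}\la\Psi,H\Psi\ra\simeq\|\Xi\|^2+\tfrac{N-1}2\la\Theta,v_{12}\Theta\ra+\eps^{-2}\la\Psi,V(x_1)\Psi\ra+\eps^{-2}\int\varrho .
\]
This gives $\|\Xi\|\le P$. By \eqref{point}, $\|T_1R\|\le P_rN\|\nabla f\|_1\le P_rb$, and the second assertion follows.

By \eqref{jensen} and \eqref{V}, $TVT\le V+Cr(1+V)$. Lemma \ref{nu} now yields $\int\|\psi\|_2^2\dd\nu\simeq1$ and
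\[
\int\mathcal E^{\rm GP}\dd\nu\lesssim\|T_1\Xi\|^2+\eps^{-2}\la\Psi,V(x_1)\Psi\ra+\eps^{-2}\int\varrho .
\]
Subtracting the two displays proves \eqref{Rlow}.
\end{proof}

The stress contains $\nabla v_a$, which is not bounded pointwise by a multiple of $v_a/a$. The next lemma deals with this.

\begin{lemma}[Close pairs]\label{close}
There is a constant $C=C(v)$ such that $(N-1)\la\Theta,\bar v\Theta\ra\lesssim C\cR'$.
\end{lemma}

\begin{proof}
Let $n_{12}$ be the number of indices $j\ge3$ with $|x_j-x_2|\le2R_0a$. It does not depend on $x_1$. Tile $\R^3$ by cubes of diameter $c_0a$, where $c_0\le R_0$ is such that $v\ge c>0$ on $|x|\le c_0$. Let $n_0$ be twice the largest number of cubes that can meet a ball of radius $2R_0a$.

\emph{The region $n_{12}\le n_0$.} Let $1_B=1_{|x|\le R_0a}$. The Poincar\'e inequality in the variable $x_1$ gives
\[
\int\bar v|\Theta|^2\dd x_1\le C\int\big(1_B|\nabla_1\Theta|^2+v_{12}|\Theta|^2\big)\dd x_1 .
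\]
We decompose
\[
\nabla_1\Theta=(1-T_1)\Xi+T_1\Xi-f\nabla_1\Phi+\sum_{j\ge3}\nabla f(x_1-x_j)\Phi_j .
\]
The vector $(1-T_1)\Xi$ is symmetric in $x_2,\dots,x_N$. For given $x_1$, at most $n_0+1$ of the other particles can play the role of particle 2 in the event $\{|x|\le R_0a,\ n_{12}\le n_0\}$. After multiplication by $N-1$, the first term therefore contributes at most
\[
(n_0+1)\|(1-T_1)\Xi\|^2\le(n_0+1)\big(\|\Xi\|^2-\|T_1\Xi\|^2\big),
\]
since $0\le T\le1$. The next two terms contribute at most $P_rNa^3$, because they are smoothed in $x_1$. In the square of the last sum, by \eqref{point}, equal indices contribute at most $P_rN^2a^3\|\nabla f\|_2^2$. Different indices contribute at most
\[
P_rN^3a^3\|\nabla f\|_\infty\|\nabla f\|_1\le P_rb .
\]
These three bounds are negligible.

\emph{The region $n_{12}>n_0$.} Define $n_{ij}$ in the same way for every pair of indices, and let $n_Q$ be the number of particles in a cube $Q$. We claim that, pointwise,
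\begin{equation}\label{comb}
\sum_{i\ne j}\bar v(x_i-x_j)1_{n_{ij}>n_0}\le Ca^{-2}\sum_{n_Q\ge3}n_Q^2\le C\sum_{i\ne j}v_{ij}1_{n_{ij}\ge1}.
\end{equation}
For the first inequality, assign each $j$ that occurs on the left to a most populated cube $Q$ among those meeting the ball of radius $2R_0a$ about $x_j$. Then $n_Q\ge3$, and $j$ has at most $Cn_Q$ partners $i$. At most $Cn_Q$ indices are assigned to $Q$, since each lies in a nearby cube containing at most $n_Q$ particles. The second inequality follows from the choice of $c_0$.

By \eqref{point},
\[
N\la\Phi,\bar v\,1_{n_{12}\ge1}\Phi\ra\le P_rN^2a^4\simeq0 .
\]
Take the expectation of \eqref{comb} in $\Psi$, and use $\Psi=\Theta+f\Phi$ on both sides. This bounds the contribution of the region $n_{12}>n_0$ by $C(N-1)\la\Theta,v_{12}\Theta\ra$, up to negligible terms.
\end{proof}

\subsection{The Momentum Balance}

Let $Y_t$ be admissible. The commutator of $H$ with the current gives
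\begin{multline}\label{virial}
\frac{\rm d}{{\rm d}t}\int Y\cdot j_t=\int\partial_tY\cdot j_t+2\la\nabla_1\Psi,S\nabla_1\Psi\ra+\tfrac{N-1}2\la\Psi,U\Psi\ra\\
-\big\la\Psi,\big(\tfrac12\Delta\dv Y+\eps^{-2}Y\cdot\nabla V\big)(x_1)\Psi\big\ra,
\end{multline}
where $U=-(Y(x_1)-Y(x_2))\cdot\nabla v_a(x)$. This identity and the commutator formula below are first checked on $C_c^\infty$, which is a core for $H$, and extend by continuity.

Lemma \ref{square} applies with $A=2S(x_1)$ and $U_0=-S(x_1)x\cdot\nabla v_a$. Indeed, $v_a$ is radial and $|x|^2|\nabla v_a|\le Cw/|x|$. Put
\[
\chi=S(x_1)x\cdot\nabla f(x).
\]
With $x_1$ frozen in $S$, we have $[h,Sx\cdot\nabla]=-4S:\nabla^2-Sx\cdot\nabla v_a$. Therefore
\begin{equation}\label{Sigma}
\Sigma=h\chi-Sx\cdot\nabla W .
\end{equation}
The term $h\chi$ is of the same order as the interaction. It describes the straining of the pair correlations by the field $Y$, and it turns out to be a time derivative.

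\begin{lemma}[The corrector]\label{corr}
Let $c_Y=(N-1)\Im\la\Psi,\chi\Phi\ra$. Then
\[
c_Y\simeq0,\qquad\frac{{\rm d}c_Y}{{\rm d}t}\simeq(N-1)\Re\la\Psi,(h\chi)\Phi\ra .
\]
\end{lemma}

\begin{proof}
Since $|\chi|+|\partial_t\chi|\le Pw$, \eqref{hardy} shows that $c_Y$ and the contribution of $\partial_t\chi$ are negligible. It remains to consider $(N-1)\Re\la\Psi,[H,\chi T_1T_2]\Psi\ra$. We have
\[
[H,\chi T_1T_2]=(h\chi)T_1T_2+\sum MT'_1T''_2-\chi T_1T_2v_{12}+\sum_{j\ge3}[v_{1j}+v_{2j},\chi T_1T_2].
\]
The first sum collects the terms with derivatives of $S$, those with one derivative on $\chi$ and one on $T$, and those with $[-\Delta+\eps^{-2}V,T]$. In each of them $T',T''$ are smoothers and $|M|\le Pw/|x|$, by \eqref{f}. They are negligible by \eqref{hardy}.

For $i\in\{1,2\}$ and $j\ge3$, the Cauchy--Schwarz inequality and \eqref{point} give
\[
\|\chi T_1T_2v_{ij}\Psi\|\le P_r\|w\|_2\,a^{1/2}\|v_{ij}^{1/2}\Psi\|,\qquad\|v_{ij}^{1/2}\chi\Phi\|\le P_r\|w\|_2\,a^{1/2}.
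\]
The first bound also holds for $v_{12}$. By \eqref{apriori}, the terms containing $v_{ij}$ thus contribute at most
\[
P_rN^2\cdot ab^{1/2}\cdot a^{1/2}N^{-1/2}\le P_rb^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{bal}]
Since $\cR'\ge0$, \eqref{b1} follows from \eqref{Rlow}. The current is the expectation of a symmetric first order operator. Replacing $\Psi$ by $T_1\Psi$ therefore changes $\int Y\cdot j_t$ by at most $Pr$, and Lemma \ref{nu} gives \eqref{b2}. The same argument applies to the first and last terms on the right of \eqref{virial}.

By \eqref{f} and \eqref{W},
\[
-\int Sx\cdot\nabla W\dd x=8\pi a\dv Y,\qquad\int f\Sigma\dd x=8\pi a\dv Y+O(Pa^2/b).
\]
In the second relation we used $\int f\,h\chi=\int W\chi$. Now insert \eqref{Sigma} into Lemma \ref{square}, and use Lemmas \ref{contact} and \ref{corr}. We obtain
\[
2\la\nabla_1\Psi,S\nabla_1\Psi\ra+\tfrac{N-1}2\la\Psi,U\Psi\ra-\frac{{\rm d}c_Y}{{\rm d}t}\simeq2\la\Xi,S\Xi\ra+\tfrac{N-1}2\la\Theta,U\Theta\ra+\eps^{-2}\int\varrho\dv Y .
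\]
By Lemma \ref{nu} and Proposition \ref{defect}, the expression inside the absolute value in \eqref{b3} therefore equals
\[
2\big(\la\Xi,S\Xi\ra-\la T_1\Xi,ST_1\Xi\ra\big)+\tfrac{N-1}2\la\Theta,U\Theta\ra,
\]
up to negligible terms. Apply \eqref{jensen} to the nonnegative fields $\|S\|_\infty\pm S$. This gives
\[
\big|\la\Xi,S\Xi\ra-\la T_1\Xi,ST_1\Xi\ra\big|\lesssim\|S\|_\infty\big(\|\Xi\|^2-\|T_1\Xi\|^2\big).
\]
Finally, $|U|\le C\|\nabla Y\|_\infty\bar v$. So Lemma \ref{close} and \eqref{Rlow} prove \eqref{b3}.
\end{proof}

\subsection{Convergence of the QM Vorticity}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{prep}, $\la\Psi_0,H\Psi_0\ra\le CN\eps^{-2}$. Let $\Psi_0'$ be the normalized projection of $\Psi_0$ onto the spectral subspace $H\le N\eps^{-10}$. Its energy is at most that of $\Psi_0$, and $\|\Psi_t-\Psi'_t\|\le C\eps^4$ for all $t$. Both states satisfy $\|\nabla_1\Psi\|\le C\eps^{-1}$. Hence, for each test field $Z$,
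\[
|\omega_{\Psi_t}(Z)-\omega_{\Psi'_t}(Z)|\le C_Z\,\eps^3\qquad\text{for all }t .
\]
Theorem \ref{bal} applies to $\Psi'_0$, and Proposition \ref{stab} finishes the proof.
\end{proof}

\subsection{Remarks on Rotation and on the Hypotheses}

If $V$ is axially symmetric, $H$ commutes with the angular momentum $L_z$. The evolution under $H-\Omega L_z$ is then the evolution under $H$, followed by a rotation through the angle $-\Omega t$. Theorem \ref{main} thus also holds in a rotating frame. For $\Omega=\bar\Omega\ell$, the term $-\bar\Omega\,e_z\times\gamma$ is added to \eqref{law}.

Lines that end on the boundary of the cloud are not covered, because Lemmas \ref{dens} and \ref{cal} use a lower bound on $\rho$. Nothing is claimed beyond the first self-intersection or singularity of the flow. The exponent $\kappa$ is small and has not been optimized, and the method does not reach the thermodynamic limit at fixed density.

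\appendix
\section{Construction of Initial States}

\begin{proof}[Proof of Proposition \ref{init}]
The Biot--Savart field
\[
\mathsf u(x)=\frac12\oint_{\gamma_0}\frac{\tau\times(x-\gamma)}{|x-\gamma|^3}\dd l
\]
has curl $\omega_{\gamma_0}$. Its circulations lie in $2\pi\mathbb Z$, so $\mathsf u=j(u_*)$ for a smooth unimodular function $u_*$ on $\R^3\setminus\gamma_0$. Near $\gamma_0$ we have $|\mathsf u|=d^{-1}+O(1+|\log d|)$, and $\mathsf u$ is bounded elsewhere.

Put $\psi=c_\eps\eta\min(d/\eps,1)u_*$, where $c_\eps=1+O(\eps^2)$ normalizes $\psi$. By \eqref{LM} and Lemma \ref{dens},
\[
\mathcal E^{\rm GP}[\psi]=E^{\rm GP}+2\pi L\ell+O(1),\qquad j(\psi)/\rho\to\mathsf u\ \text{ in }L^1_{\rm loc}(\cD).
\]
Moreover, $\|\psi\|_\infty\le C$.

Let $\Psi_0$ be the normalization of $\prod_{i<j}f(x_i-x_j)\prod_j\psi(x_j)$, with $f$ as in Section 4.2. We use
\[
1-\sum_{j\ge2}\big(1-f(x_1-x_j)^2\big)\le\prod_{j\ge2}f(x_1-x_j)^2\le1,\qquad N\|1-f^2\|_1\le Pb^2 .
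\]
These bounds show that removing one particle changes the normalization integral by a factor $1+O(Pb^2)$. They also show that the one-particle density and the current of $\Psi_0$ equal $|\psi|^2$ and $j(\psi)$ up to such a factor, pointwise. This gives the first condition in \eqref{prep}.

In the energy per particle, the terms linear in $\nabla f$ are at most $PN\|\nabla f\|_1\le Pb$. The terms with gradients of two different pair factors are at most $PN^2\|\nabla f\|_1^2\le Pb^2$. By Young's inequality, the remaining pair terms are at most
\[
(1+Pb^2)\,\frac N2\,\|\psi\|_4^4\int\big(2|\nabla f|^2+v_af^2\big)=\eps^{-2}\|\psi\|_4^4+O(Pb^2+Pa/b).
\]
Hence $N^{-1}\la\Psi_0,H\Psi_0\ra\le\mathcal E^{\rm GP}[\psi]+o(1)$, which is the second condition in \eqref{prep}.
\end{proof}

\end{document}
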